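# The derived length of subgroups of Cremona groups of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the largest derived length of a solvable subgroup of $\operatorname{Bir}(\mathbb P^n_{\mathbb C})$ is $2n+1$, for every $n\ge1$. The upper bound holds for every rationally connected variety of dimension $n$. The proof is an induction along invariant fibrations, with two main ingredients. The first is a bound for groups in which a derived subgroup is finite. The second is a theorem on birational maps of dynamical degree one, proved with a Wronskian on the square of the variety.

## 1. Introduction

We write $D^iG$ for the derived series of a group $G$, $G'=D^1G$ for its derived subgroup, and $\ell(G)$ for its derived length when $G$ is solvable. The supremum of $\ell(G)$ over the solvable subgroups of a group $\Gamma$ is denoted by $\psi(\Gamma)$. Varieties are complex and projective.

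Zassenhaus showed that $\psi(\mathrm{GL}_n)$ is finite, and Newman [N] determined it. Furter and Poloni [FP] proved $\psi(\operatorname{Aut}(\mathbb A^2))=5$ and asked whether $\psi(\operatorname{Aut}(\mathbb A^n))$ is finite. For germs of diffeomorphisms of $(\mathbb C^n,0)$, Ribón [R] obtained the value $2n+1$ when $2\le n\le5$. For the plane Cremona group, Urech [U] gave the bound $8$, and Furter and Hedén [FH] proved
$$\psi(\operatorname{Bir}(\mathbb P^2))=5 .$$

In higher dimension, the published bounds that we know concern special subgroups of $\operatorname{Bir}(X)$, where $\dim X=n$. Connected solvable subgroups have derived length at most $2n$ (Regeta, Urech and van Santen [RUS]). Polycyclic subgroups have a finite-index subgroup of derived length at most $n+1$ (Golota [G], extending work of Abboud). We treat all solvable subgroups and find the exact value.

**Theorem 1.** *Let $X$ be a rationally connected variety of dimension $n\ge1$. Then $\psi(\operatorname{Bir}(X))\le 2n+1$. Moreover,*
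$$\psi(\operatorname{Bir}(\mathbb P^n))=2n+1 .$$

*Remark.* Some hypothesis on $X$ is needed, because every finite group acts faithfully on a curve. The upper bound extends to all fields of characteristic zero by the Lefschetz principle. The case $n=2$ is the theorem of [FH], and it starts our induction.

The induction rests on the next two results.

**Theorem 2.** *Let $X$ be rationally connected of dimension $n\geq3$, and let $G\subseteq\operatorname{Bir}(X)$ be solvable. Put $c=3$ if $n=3$, and $c=2n-2$ if $n\ge4$. If $D^cG$ is finite, then $\ell(G)\le2n+1$.*

Here $G$ itself may be infinite. In the next statement, $\lambda_1$ is the first dynamical degree, and the degree of a rational function is the degree of its polar divisor for a fixed polarisation.

**Theorem 3** (Bounded function theorem). *Let $f$ be a birational transformation of a variety of positive dimension, with $\lambda_1(f)=1$. Then there is a non-constant rational function $u$ such that the degrees of the functions $u\circ f^i$, $i\in\mathbb Z$, are bounded.*

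For surfaces, Theorem 3 follows from the work of Gizatullin and of Diller and Favre.

These results are combined as follows. Choose a $G$-invariant fibration whose fibres, of dimension $r$, cannot be fibred further in an invariant way, and let $N$ be the kernel of the action on the base. Suppose that $N$ contains an infinite abelian normal subgroup of $G$ on which $\lambda_1=1$. Then Theorem 3 makes the generic fibre homogeneous under a commutative algebraic group, and the fibration adds at most $2r$ to the derived length. If there is no such subgroup, an early term of the derived series is finite, and Theorem 2 applies. The division into a finite part and a dynamical part is modelled on [FH].

Section 2 proves Theorem 2. Section 3 prepares the proof of Theorem 3, which occupies Section 4. Section 5 studies the kernel $N$, and Section 6 proves Theorem 1.

**Sources of the methods.** Lemma 5 follows the approach of Kollár and Zhuang [KZ] and Haution [H]. The invariant in Lemma 8 is a form of the one introduced by Kontsevich, Pestun and Tschinkel [KPT]. Section 3 uses the differentiation method of Ein, Küchle and Lazarsfeld and of Nakamaye, and is close to the successive minima of Ambro and Ito and to Philippon's zero estimates. The link between bounded quotients and invariant functions on $X\times X$ is studied by Bell, Moosa and Satriano. Lemma 14 is a birational analogue of the rank bound of Dinh and Sibony.

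Section 4 compares a determinant on $X\times X$ with its multiplicities along many graphs. This idea is adapted from an argument for finite cyclic groups, using Frobenius, which I recall from OpenAI's 2026 preprints on the index of Calabi–Yau varieties. I cannot give a precise reference, and no result from there is used.

## 2. Groups with a finite derived subgroup

### 2.1. Linear groups

Let $\rho(d)$ be the largest derived length of a solvable subgroup of $\mathrm{GL}_d$ over an arbitrary field. Newman's formula [N, Theorem A] gives:

| $d$ | 1 | 2 | 3 | 4 | 5, 6, 7 | 8 | 9 | 10 to 17 |
|---|---|---|---|---|---|---|---|---|
| $\rho(d)$ | 1 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |

It also gives $\rho(d)\le2d-1$ for $d\ge3$, and $\rho(2d)\le d+3$ for $d\ge7$.

**Lemma 4.** *Let $H\subseteq\mathrm{GL}_d(\mathbb F_p)$ be solvable and irreducible.*

1. *We have $\ell(H)\le\rho(d+2)-2$.*
2. *Let $p=2$. Then $\ell(H)\le2$ for $d\le3$, $\ell(H)\le3$ for $d\le5$, and $\ell(H)\le6$ for $d\le11$. If $d=6$ and $\ell(H)=6$, then $H$ is conjugate to $\Gamma\mathrm U_3(2)=3^{1+2}\rtimes\mathrm{GL}_2(3)$.*

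*Proof.* (1) Let $V=\mathbb F_p^d$. Consider the block triangular subgroup of $\mathrm{GL}_{d+2}$ with diagonal blocks $1,H,1$. For $i<\ell(H)$, Clifford's theorem gives $[V,D^iH]=V$ and $[V^*,D^iH]=V^*$. Hence the $\ell(H)$-th derived subgroup of this group is non-abelian.

(2) By Suprunenko's structure theorem [S], a primitive solvable subgroup of $\mathrm{GL}_d(2)$ is metacyclic unless $d=au$, where $u>1$ and every prime factor of $u$ divides $2^a-1$. For $d\le11$ this forces $(a,u)=(2,3)$, and the group then lies in $\Gamma\mathrm U_3(2)$. A subgroup of $\Gamma\mathrm U_3(2)$ of derived length $6$ surjects onto $\mathrm{GL}_2(3)$ and meets $3^{1+2}$ in a non-abelian group, so it is the whole group.

An imprimitive $H$ permutes $j\le d/2$ blocks with metacyclic primitive action. Thus $\ell(H)\le2+\psi(\mathfrak S_j)\le5$. Finally, $H$ is primitive when $d$ is prime, and $j=2$ when $d=4$. ∎

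### 2.2. Finite $p$-groups

Say that a finite group is of *class $\mathcal C_n$* if it acts faithfully on a rationally connected variety of dimension $n$. Passing to quotient varieties shows that this class is closed under subquotients. For a prime $p$, put $e=\lfloor n/(p-1)\rfloor$.

**Lemma 5.** *Let $P$ be a $p$-group acting faithfully on a rationally connected variety $X$ of dimension $n$.*

1. *There is an abelian subgroup $I$, generated by $n$ elements, with $[P:IP']\le p^e$. Every point stabiliser of $P/P'$ on a smooth model of $X/P'$ is the image of an abelian subgroup of $P$.*
2. *If $P$ is abelian and $r_i=\dim P^{p^i}/P^{p^{i+1}}$, then $\sum_i\max(r_i-n,0)\le e$.*
3. *We have $\ell(P)\le e+1$. The $p^e$-th powers in $P$ centralise every abelian normal subgroup.*

*Proof.* A twisted form of a smooth rationally connected $n$-fold has $\chi(\mathcal O)=1$. The denominator of the $n$-th Todd polynomial has $p$-part $p^e$. By Riemann–Roch and the moving lemma for zero-cycles, every dense open subset of such a form therefore contains a closed point whose degree is not divisible by $p^{e+1}$.

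(1) Let $Y$ be a smooth model of $X/P'$. Twist it by a surjection onto $P/P'$ from the absolute Galois group of $\mathbb C((t_1))\cdots((t_m))$. Specialising a closed point as above, we get a point of $Y$ fixed by a subgroup of index at most $p^e$.

A point stabiliser on $Y$ is abelian and acts diagonally in suitable local coordinates. It therefore preserves a monomial valuation with value group $\mathbb Z^n$ and residue field $\mathbb C$. The decomposition group of an extension of this valuation to $\mathbb C(X)$ is abelian and generated by $n$ elements, and its image contains the stabiliser. This proves (1), and (2) follows.

(3) Let $z\in P$ be central of order $p$. Twist a smooth model of $X/\langle z\rangle$ by a generic $P/\langle z\rangle$-torsor. Let $\beta$ be the Brauer class obstructing a lift of this torsor to $P$. By Karpenko and Merkurjev [KM, Theorem 4.4], the index of $\beta$ is the least degree of a representation of $P$ on which $z$ acts as a given non-trivial scalar.

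The torsor lifts over the residue field of any closed point in the image of the free locus of $X$. So this index is at most $p^e$. Letting $z$ vary, we obtain a faithful representation whose irreducible constituents have degree at most $p^e$.

The constituents are monomial, whence $\ell(P)\le e+1$. In each constituent, an element $x\in P$ permutes at most $p^e$ eigenspaces of a given abelian normal subgroup, so $x^{p^e}$ preserves all of them. ∎

**Lemma 6.** *Let $P$ be a $p$-group of class $\mathcal C_n$. Assume that $[A,P,P,P]=1$ whenever $A$ is an abelian quotient of two characteristic subgroups and has exponent at most $p^{e+3}$. Then $\ell(P)\le3$.*

*Proof.* Let $\gamma_i$ be the lower central series, and put $R=\gamma_4$, which contains $D^2P$. Suppose $R'\ne1$. After factoring out $[R',P]R'^p$, we may assume that $R'$ is central of exponent $p$. Put $s=e+3$, $q=p^e$ and $A=R/R'$, written additively.

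For $h\in P$, let $u=h-1\in\operatorname{End}(A)$. The hypothesis gives $u^3A\subseteq p^sA$, and Lemma 5(3) gives $h^q=1$ on $A$. Thus
$$qu(1+\alpha u+\beta u^2)\in u^4\mathbb Z[u],\qquad \alpha=\tfrac{q-1}2,\quad\beta=\tfrac{(q-1)(q-2)}6 .$$
Multiply by the $p$-integral polynomial $p^2(1-\alpha u+(\alpha^2-\beta)u^2)$. We obtain $p^{e+2}uA\subseteq u^4A\subseteq p^suA$, so $p^{e+2}uA=0$.

It follows that $[r,h]^{p^s}=1$ for all $r\in R$. Since $r\mapsto r^{p^s}$ is an endomorphism of $R$, the subgroup $R^{p^s}$ is central in $P$. The hypothesis also gives $\gamma_7\subseteq R'R^{p^s}$. Hence $\gamma_8=1$, which contradicts $1\neq R'\subseteq\gamma_8$. ∎

### 2.3. Dimension at least four

Let $G$ be as in Theorem 2. A *$G$-subquotient* is a quotient of two normal subgroups of $G$ contained in $D^cG$.

For an abelian $G$-subquotient $A$, let $\mu_j$ be the least length of a $G$-invariant filtration whose factors are centralised by $D^jG$. A group centralising two adjacent factors acts on their union through an abelian group. Therefore
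$$\mu_{j+1}\le\lceil\mu_j/2\rceil .$$

**Lemma 7.** *Let $n\ge4$, and let $A$ be an abelian $G$-subquotient of exponent dividing $p^{e+3}$. If $p=2$ or $n\ge6$, then $\mu_{2n-2}\le3$.*

*Proof.* There are at most $e+3$ layers $p^iA/p^{i+1}A$. Each is a quotient of the preceding one, and has dimension at most $n+e$ by Lemma 5(2). If $n\ge7$, this gives $\mu_{n+3}\le n+3$. If $n=6$ and $p$ is odd, it gives $\mu_9\le6$. Both bounds suffice.

Now let $p=2$ and $4\le n\le6$. By Lemma 5(2), $|A|=2^m$ with $m\le n(n+4)$. If $A$ has a $G$-composition factor of dimension $12$, then $n=6$ and $A$ is that factor, so $\mu_{10}=1$. Assume that there is none.

Call a composition factor *large* if its dimension is at least $6$, and let $h$ be the number of large factors. By Lemma 4, $D^6G$ centralises each large factor, and $D^3G$ centralises each of the others. So $D^6G$ centralises any run of eight consecutive factors that are not large, and
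$$\mu_6\le2h+1+\lfloor(m-6h)/8\rfloor .$$
For $n=6$ we have $h\le10$, so $\mu_6\le21$ and $\mu_{10}\le2$. For $n=5$, Lemma 5(2) gives $h\le5$, so $\mu_6\le12$ and $\mu_8\le3$.

There remains $n=4$, where $m\le32$ and we need $\mu_6\le3$.

- If $h\ge2$, Lemma 5(2) forces $A$ to consist of two irreducible layers of dimension $6$.
- If $h=1$, the other factors contribute dimension at most $2$ to each of at most seven layers. Each is centralised by $D^2G$. Hence $D^6G$ centralises the part above the large factor and the part below it.
- If $h=0$, merge adjacent factors of order $2$ in pairs. Any two adjacent factors of the new filtration have total dimension at least $3$. Thus $\mu_3\le21$, and $\mu_6\le3$. ∎

*Proof of Theorem 2 for $n\ge4$.* Put $H=D^{2n-2}G$. This group centralises every chief factor of $G$ inside $H$. For $p=2$ or $n\ge6$, this follows from Lemma 7 and the normality of $H$. For $p$ odd and $n\le5$, it follows from Lemmas 5(2) and 4(1). So $H$ is nilpotent.

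Each Sylow subgroup of $H$ has derived length at most $3$: use Lemma 5(3) if $p$ is odd and $n\le5$, and Lemmas 6 and 7 otherwise. Hence $\ell(G)\le2n+1$. ∎

### 2.4. Dimension three

In dimension three, Lemma 5 leaves one configuration, modelled on the group $2^{1+6}.\Gamma\mathrm U_3(2)$ of derived length $8$. We exclude it with a birational invariant.

Let $W=\mathbb F_4^3$, with its standard Hermitian form $h$. View $W$ as a symplectic space over $\mathbb F_2$, with the form $\operatorname{tr}h$.

**Lemma 8.** *There is no faithful action of $W$ on a rationally connected threefold $X$ with both of the following properties:*

- *point stabilisers on all smooth models are isotropic;*
- *the normaliser of $W$ in $\operatorname{Bir}(X)$ induces every element of $\mathrm U_3(2)$.*

*Proof.* **1) The invariant.** For a Lagrangian $I\subset W$, let $\mathrm{St}(I)$ be the $\mathbb F_2$-space generated by the unordered bases of $I$, subject to
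$$[a,b,c]=[a+b,a,c]+[a+b,b,c].\tag{1}$$
Relation (1) rewrites every symbol in terms of the eight bases opposite to a fixed flag. So $\mathrm{St}(I)$ is the Steinberg module of $\mathrm{GL}(I)$. We view its elements as functions on the flags $\langle v\rangle\subset J\subset I$, a basis giving the indicator function of its six flags. For fixed $v$, these functions sum to zero over $J$.

At a point with stabiliser $I$ on a smooth model, the reflections in $I$ form a basis. Let $\xi_I\in\mathrm{St}(I)$ be the sum of these bases over the $W$-orbits of such points.

Blowing up an invariant smooth curve replaces a basis by the right-hand side of (1). Blowing up a point replaces it by $[s,b,c]+[a,s,c]+[a,b,s]$ with $s=a+b+c$, which also equals $[a,b,c]$ by (1). By equivariant weak factorisation [AKMW], $\xi=(\xi_I)$ is an equivariant birational invariant. In particular, it is fixed by $\mathrm U_3(2)$.

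**2) Two properties of $\xi$.** Choose a smooth model $Y$ of $X/W$ on which the branch divisor has simple normal crossings. Label each component by the generator of its inertia group. Blow up the curves where equal labels meet, and then the points where three labels have sum zero. The labels at each point are now independent, so the normalisation of $Y$ in $\mathbb C(X)$ is smooth. We take it as $X$.

Let $B_g$ be the sum of the components labelled $g$. The eigensheaves of the cover are $\mathcal O(-L_\nu)$, for $\nu\in W^*$, where $2L_\nu\sim\sum_{\nu(g)=1}B_g$. Consequently, for $a\ne b$,
$$\sum_g(B_aB_bB_g)\,g=0\quad\text{in }W.\tag{2}$$
Put $J=\langle a,b\rangle$ and reduce (2) modulo $J$. The three Lagrangians containing $J$ correspond to the non-zero vectors of $J^\perp/J$. We obtain:

**(A)** The value of $\xi_I$ on $\langle v\rangle\subset J\subset I$ does not depend on the Lagrangian $I\supset J$.

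Next, apply Riemann–Roch to $\chi(\mathcal O_X)=\sum_\nu\chi(Y,-L_\nu)$. Any $j$ independent vectors take the value $1$ under exactly $2^{6-j}$ forms $\nu$. Hence only the cubic term survives modulo $2$, and
$$\chi(\mathcal O_X)\equiv\sum_{\{a,b,c\}}B_aB_bB_c+\sum_{\{a,b\}}B_aB_b(B_a+B_b)\pmod2 .$$

Take a generic linear map $W\to\kappa^2$, where $\kappa$ is a large field of characteristic $2$. Let $|a,b|$ be the determinant of the images of $a$ and $b$. Applying the linear form $g\mapsto|g,a+b|/|a,b|$ to (2) expresses $B_aB_b(B_a+B_b)$ through the triple points. We find that $\chi(\mathcal O_X)$ equals, in $\kappa$, the sum over the triple points of
$$\varphi(a,b,c)=1+\frac{x+y}z+\frac{y+z}x+\frac{z+x}y,\qquad(x,y,z)=(|b,c|,|c,a|,|a,b|).$$
The two bases on the right of (1) give the triples $(y,x+y,z)$ and $(x,x+y,z)$. Substitution shows that $\varphi$ respects (1). Therefore:

**(B)** The parity of $\chi(\mathcal O_X)$ is a linear function of $\xi$.

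**3) Conclusion.** A Lagrangian that spans $W$ over $\mathbb F_4$ is the $\mathbb F_2$-span of a unique unordered orthonormal basis. There are $108$ of these, and $\mathrm U_3(2)$ permutes them transitively with stabiliser $\mathfrak S_3$. The Steinberg module is projective, with Brauer character $-1$ on elements of order $3$. Its $\mathfrak S_3$-invariants thus form a line, spanned by the symbol of the orthonormal basis. So on these Lagrangians, $\xi$ is this symbol times a constant $\alpha\in\mathbb F_2$.

There are four orthogonal decompositions of $W$ into $\mathbb F_4$-lines. Each gives an action on $(\mathbb P^1)^3$, in which every line acts on one factor as a Klein group. The corresponding invariant $\xi^{(j)}$ is the sum of the $27$ orthonormal bases adapted to the decomposition. So $\xi'=\xi-\alpha\sum_{j=1}^4\xi^{(j)}$ satisfies (A) and vanishes on the $108$ Lagrangians.

Any other Lagrangian $I$ contains a unique $\mathbb F_4$-line $l$, and spans $l^\perp$ over $\mathbb F_4$. A plane $J\neq l$ of $I$ also spans $l^\perp$, so the two other Lagrangians through $J$ are among the $108$. By (A), $\xi'_I$ vanishes on all flags with $J\ne l$. Its sums over $J$ vanish, so $\xi'_I=0$.

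Thus $\xi'=0$. By (B), $1=\chi(\mathcal O_X)\equiv4\alpha\pmod 2$, a contradiction. ∎

*Proof of Theorem 2 for $n=3$.* Put $N=D^3G$ and suppose $D^7G\ne1$. Divide $G$ and $X$ by a normal subgroup of $G$ that is maximal among those contained in $N$ and not containing $D^7G$. The Fitting subgroup $P$ of $N$ is then a $p$-group, and $C_N(P)\subseteq P$. If $j\ge3$ and $D^jG$ acts on $P$ as a $p$-group, it follows that $D^jG\subseteq P$.

If $p$ is odd, the chief factors in $P$ have dimension at most $4$. Lemma 4(1) gives $D^5G\subseteq P$, and Lemma 5(3) gives $\ell(P)\le2$. This is a contradiction, so $p=2$.

Since $\ell(P)\le4$, we have $N\ne P$. So the group $O$ generated by the elements of odd order of $N$ acts non-trivially on $P$. If $O$ acts non-trivially on an abelian $G$-subquotient $A$ of $P$, then $A$ has a composition factor of dimension $6$, by Lemma 4(2). By Lemma 5(2), $A$ is then irreducible of order $2^6$. This applies to $W=P/P'$, and shows that $P=[P,O]$.

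The group $P$ has class at most $2$. Indeed, if $O$ centralises $P'/D^2P$, then it centralises $P'$, and so does $[P,O]=P$. Otherwise $P'/D^2P$ is irreducible, so $\gamma_3(P)=D^2P\subseteq\gamma_4(P)$.

Hence $D^5G\not\subseteq P$, and $D^5G$ acts non-trivially on $W$. By Lemma 4(2), $G$ induces $\Gamma\mathrm U_3(2)$ on $W$. Thus $D^6G\subseteq P$ and $P'\neq1$. After a further quotient, we may assume that $P'$ is irreducible.

Its dual then embeds in the space of alternating $\mathbb F_2$-forms on $W$. This space is the sum of three non-isomorphic irreducible modules:

- the line spanned by $\operatorname{tr}h$;
- its complement, of dimension $8$, among the traces of Hermitian forms;
- the traces of alternating $\mathbb F_4$-forms, of dimension $6$.

The second is excluded by Lemma 5(2). For the third, commuting elements of $P$ have $\mathbb F_4$-proportional images in $W$. Then $[P:IP']\ge16$ for all abelian $I$, contrary to Lemma 5(1).

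So the commutator form is $\operatorname{tr}h$. By Lemma 5(1), the action of $W$ on $X/P'$ has isotropic stabilisers. This contradicts Lemma 8. ∎

## 3. Geometric tools for the bounded function theorem

For a group $\Gamma\subseteq\operatorname{Bir}(X)$, let $\mathcal B(\Gamma)$ be the set of rational functions whose $\Gamma$-orbit has bounded degree. Looking at polar divisors shows that it is an algebraically closed subfield of $\mathbb C(X)$. It is unchanged when $\Gamma$ is replaced by a subgroup of finite index.

On a subfield, degrees measured on $X$ and on a model of the subfield are comparable. So $\Gamma$ acts with bounded degree on a model of $\mathcal B(\Gamma)$, and $\lambda_1$ does not increase on passing to an invariant subfield.

Throughout Sections 3 and 4, $(X,f)$ is a counterexample to Theorem 3 of minimal dimension $n$, with $X$ smooth. Then $X$ is not of general type, since $f$ has infinite order. Moreover:

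**(H1)** No $f$-invariant subfield has transcendence degree strictly between $0$ and $n$.

**(H2)** No positive power of $f\times f$ has a non-constant invariant function on $X\times X$. In particular, the same holds for $f$ on $X$.

Indeed, (H1) follows from minimality. For (H2), let $h(x,y)$ be invariant under $f^j\times f^j$ and depend on $x$, say. For very general $y$, the functions $h(f^{ji}(\cdot),y)=h(\cdot,f^{-ji}y)$ are non-constant and of bounded degree.

Fix a countable algebraically closed field of definition $k\subset\mathbb C$. A complex point is *generic* if it lies on no proper subvariety defined over $k$. Smooth models over $k$ all have the same generic points, and $\operatorname{Aut}(\mathbb C/k)$ permutes these points transitively.

### 3.1. Almost invariant divisors

We use big $\mathbb Q$-divisors $L=K+\Delta$ on smooth models over $k$, where $K$ is the canonical class and $\Delta$ is semiample. On a higher model, $L$ means the canonical class of that model plus the pull-back of $\Delta$. This does not change the spaces $H^0(mL)$. The integer $m$ is always sufficiently divisible.

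Put $f^{i*}L=K+f^{i*}\Delta$. Call $L$ *$N$-stable* if $2L-f^{i*}L$ is big on a common model for all $|i|\le N$. In that case, pull-back followed by multiplication by a section defined over $k$ gives injective linear maps
$$\iota_i\colon H^0(mL)\to H^0(2mL),\qquad\operatorname{ord}_x\iota_i(s)=\operatorname{ord}_{f^ix}s\quad(x\text{ generic}).\tag{3}$$

For a finite set $\Sigma$ of generic points, put $\operatorname{ord}_\Sigma=\min_{x\in\Sigma}\operatorname{ord}_x$ and
$$T_\Sigma(L)=\sup\{\operatorname{ord}_\Sigma(s)/m:\ 0\ne s\in H^0(mL)\}.$$
Write $T(L)$ when $\Sigma$ is one point.

Let $\varepsilon(L)>0$ be the moving Seshadri constant at a generic point. By [ELMNP, §6], $m\varepsilon(L)$ is asymptotic both to the Seshadri constant of the moving part of $|mL|$ and to the largest order of jets separated by $|mL|$. Counting jets gives $\varepsilon(L)^n\le\operatorname{vol}(L)\le T(L)^n$.

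**Lemma 9.** *For every $N$, there is an $N$-stable divisor $L$ with $\varepsilon(L)\le2n+2$.*

*Proof.* Let $H$ be very ample, let $\theta<1$ be a rational number close to $1$, and put $M=\sum_{|i|\le j}\theta^{|i|}f^{i*}H$. We order divisors by pseudo-effectivity.

Siu's inequality gives $f^{i*}H\le C\deg(f^i)H$, and $\deg(f^i)$ grows subexponentially in $|i|$. So for large $j$, the end terms are negligible and $(f^{\pm1})^*M\le\theta^{-2}M$. We may thus assume that $f^{i*}M\le\frac32M$ for $|i|\le N$.

Let $t_0=\inf\{t>0:K+tM\text{ is big}\}$. For rational $t>2t_0$, the divisor $L=K+tM$ is $N$-stable, because $2L-f^{i*}L\ge K+\frac t2M$.

If $t_0=0$, then $\operatorname{vol}(L)\to\operatorname{vol}(K)=0$ as $t\to0$, and a small $t$ will do. If $t_0>0$, take $2t_0<t<3t_0$. Suppose that $\varepsilon(L)>2n+2$. Then the bundle of $(2n+2)m$-jets of $mL$ is generically generated for large $m$. Its determinant is a positive multiple of $L+2K=3K+tM$, which is therefore effective. This contradicts $t<3t_0$. ∎

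**Lemma 10.** *A non-zero section $s$ of $(\Omega^1)^{\otimes j}\otimes\mathcal O(mL)$ on a smooth model satisfies*
$$\operatorname{ord}_\Sigma s\le(j+m)T_\Sigma(L)+nj .$$

*Proof.* We use the following consequence of a theorem of Campana and Păun. If $\Delta$ is semiample and $K+\Delta$ is pseudo-effective, then $j(K+\Delta)-\mathcal L$ is pseudo-effective for every invertible subsheaf $\mathcal L\subseteq(\Omega^1)^{\otimes j}$. Indeed, [CP, Theorem 1.3] gives $\mu_{\max,\alpha}(\Omega^1)\le(K+\Delta)\cdot\alpha$ for every movable class $\alpha$. Maximal slopes add under tensor product [GKP], and the movable cone is dual to the pseudo-effective cone [BDPP].

Apply this on the blow-up $\pi$ of $\Sigma$, with exceptional divisor $E$, to $\mathcal L=(\operatorname{ord}_\Sigma s)E-m\pi^*L$. It shows that $(j+m)\pi^*L-(\operatorname{ord}_\Sigma s-j(n-1))E$ is pseudo-effective. As $L$ is big, the inequality follows. ∎

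### 3.2. A distance between generic points

For a generic point $z$, put
$$\delta(\Sigma,z)=\sup\{(\operatorname{ord}_\Sigma s-\operatorname{ord}_zs)/m:\ 0\neq s\in H^0(mL)\}.$$
Clearly $\delta(\Sigma,w)\le\delta(\Sigma,z)+\delta(z,w)$. If $L$ is $N$-stable, (3) gives
$$\delta(f^i\Sigma,f^iz)\le2\delta(\Sigma,z)\qquad(|i|\le N).\tag{4}$$

**Lemma 11.** *We have $\delta(\Sigma,z)\le t$ if and only if, for all $m$, every $s\in H^0(mL)$ with $\operatorname{ord}_\Sigma s>tm$ vanishes at $z$.*

*Proof.* One direction is clear. For the other, let a derivation $\partial$ of $\mathbb C/k$ act on $H^0(mL)$ through the coefficients in a basis defined over $k$. Choose local coordinates and a trivialisation over $k$. Write $s_\alpha(w)$ for the partial derivative of $s$ of multi-index $\alpha$ at a generic point $w$. Then
$$\partial(s_\alpha(w))=(\partial s)_\alpha(w)+\sum_i\partial(w_i)\,s_{\alpha+e_i}(w).$$
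So $\partial$ lowers the order at each generic point by at most one. The coordinates of $z$ are algebraically independent over $k$, so the values $\partial(z_i)$ can be prescribed. Thus some $\partial$ lowers a positive order at $z$ by exactly one.

Starting from $s$ with $\operatorname{ord}_\Sigma s-\operatorname{ord}_zs>tm$, we reach a section with $\operatorname{ord}_\Sigma>tm$ that does not vanish at $z$. ∎

Let $B(\Sigma,t)$ be the Zariski closure of $\{z:\delta(\Sigma,z)\le t\}$. By Lemma 11 and noetherianity, for all sufficiently divisible $m$ it consists of those components of the base locus of $\{s\in H^0(mL):\operatorname{ord}_\Sigma s>tm\}$ that contain a generic point. It is defined over $k(\Sigma)$, and it is a proper subset exactly when $t<T_\Sigma(L)$.

**Lemma 12.** *If $L$ is $1$-stable, then $T(L)\le\Lambda\varepsilon(L)$, where $\Lambda=4^{n+1}$.*

*Proof.* Let $x$ be generic. If $B(x,t)$ is finite, then $x$ is an isolated base point of a system of sections of order greater than $tm$ at $x$, so $\varepsilon(L)\ge t$. Hence, if the lemma fails, there is a $t$ such that $B(x,t)$ and $B(x,4t)$ have the same dimension $d$, with $0<d<n$.

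For $t\le s\le2t$, let $E_s(x)$ be the algebraic closure of the field of definition over $k$ of the $d$-dimensional components of $B(x,s)$. It lies in $\overline{k(x)}$. We claim that its transcendence degree over $k$ is $n-d$.

It is at least $n-d$, because these components contain generic points. Conversely, choose $y$ on one of them with $\operatorname{trdeg}(k(x,y)/k(x))=d$. This point is generic, and $B(y,s)\subseteq B(x,2s)$. The $d$-dimensional components of $B(y,s)$ are therefore components of $B(x,2s)$, so
$$E_s(y)\subseteq\overline{k(x)}\cap\overline{k(y)}.$$
Thus $y$ has transcendence degree at least $d$ over $E_s(y)$. This proves the claim for $y$, and hence for all generic points.

The inclusions $B(x,t)\subseteq B(x,2t)$ and $f(B(x,t))\subseteq B(fx,2t)$ give $E_t(x)\subseteq E_{2t}(x)$ and $E_t(x)\subseteq E_{2t}(fx)$. By the claim, both are equalities. So $E_t(fx)=E_t(x)$.

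The field $\{u\in k(X):u(x)\in E_t(x)\}$ is then $f$-invariant. Its transcendence degree is $n-d$, since the union of the $d$-dimensional components is defined over $k(x)$. This contradicts (H1). ∎

### 3.3. A zero estimate

Let $(Y,F,L_Y)$ be either $(X,f,L)$ or $(X\times X,f\times f,L\boxtimes L)$. The definitions above, (4) and Lemma 11 apply to both. Tensor products of sections show that $\varepsilon(L_Y)\ge\varepsilon(L)$ and $T(L_Y)\le2T(L)$.

**Lemma 13.** *For every $\eta>0$, there is an $N=N(n,\eta)$ with the following property. If $L$ is $N$-stable, $y\in Y$ is generic and $\Sigma=\{F^iy:|i|\le N\}$, then $T_\Sigma(L_Y)\le\eta\,\varepsilon(L)$.*

*Proof.* Write $d=\dim Y$ and $\varepsilon=\varepsilon(L)$. Take $N=2nM$ with $M$ large. For $0\le a\le d$, put
$$t_a=4^{a-d}\eta\varepsilon,\qquad\Sigma_a=\{F^iy:|i|\le aM\}.$$
If the conclusion fails, the sets $B(\Sigma_a,t_a)$ form an increasing sequence of non-empty proper subsets. Two consecutive ones, of indices $a$ and $a+1$, have the same dimension $b$. Let $Z$ be a $b$-dimensional component of the first.

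By (4), the varieties $F^iZ$, $|i|\le M$, lie in $B(\Sigma_{a+1},2t_a)$. They are therefore components of $B(\Sigma_{a+1},4t_a)$. Every section of $mL_Y$ of order greater than $4t_am$ on $\Sigma_{a+1}$ has multiplicity at least $2t_am$ along each of them.

These varieties are distinct. Otherwise, the orbit of a generic point under some $F^j$ would lie in a hypersurface $\sum c_lu_l=0$, with $u_l\in k(Y)$ linearly independent over $k$. The Casorati determinant $\det(u_l\circ F^{ji})$ would vanish. The $u_l$ would then be linearly dependent over the field of $F^j$-invariants, which is $k$ by (H2).

Pass to a model on which the moving part $L_m$ of $|mL_Y|$ is free. For large $m$, its Seshadri constant at generic points is at least $m\varepsilon/2$, so $L_m^b\cdot F^iZ\ge(m\varepsilon/2)^b$. Intersect $d-b$ general sections as above, discarding at each step the components of larger dimension that lie in their base locus. Since $L_m$ is nef, Bézout's inequality gives
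$$(2M+1)(2t_a)^{d-b}(\varepsilon/2)^b\le\operatorname{vol}(L_Y)\le(2\Lambda\varepsilon)^d .$$
This is impossible when $M$ is large in terms of $n$ and $\eta$. ∎

## 4. The bounded function theorem

*Proof of Theorem 3.* We make four choices, in this order:

- a small constant $c=c(n)\in(0,1)$, specified in step 1;
- a positive number $\eta<c/(6n+10)$;
- the integer $N=N(n,\eta)$ of Lemma 13;
- an $N$-stable divisor $L$ with $\varepsilon=\varepsilon(L)\le2n+2$, given by Lemma 9.

Work on a model on which all the maps $\iota_i$ are defined. For large $m$, put
$$V=H^0(mL)\otimes H^0(mL),\qquad R=\dim V,\qquad u=\lceil c\varepsilon m\rceil,\qquad q=\lceil\eta\varepsilon m\rceil .$$
Separation of jets gives $R\ge(\varepsilon m/2)^{2n}/(n!)^2$.

**1) Many sections vanish along each graph.** For $|l|\le N$, let $V_l\subseteq V$ consist of the sections of order at least $u$ along the graph of $f^l$. We claim that $\dim V_l\ge R/2$.

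Embed $V$ in $H^0(mL)\otimes H^0(2mL)$ by $\mathrm{id}\otimes\iota_l$, and filter by the order along the diagonal. The $j$-th graded piece embeds in $H^0(\operatorname{Sym}^j\Omega^1\otimes\mathcal O(3mL))$. For $j<u$, Lemmas 10 and 12 show that a non-zero section of this bundle has order at most $C\varepsilon m$ at a generic point, where $C=(2n+5)\Lambda+n$. Hence
$$\operatorname{codim}V_l\le u^n(C\varepsilon m+1)^n .$$
This is at most $R/2$ if $c$ is small in terms of $n$ and $m$ is large.

**2) A non-zero Wronskian.** Let $(x,y)$ be a generic point of $X\times X$. For $|i|\le N$ and $|\alpha|\le q$, define
$$\phi_{i,\alpha}\colon V\to H^0(2mL),\qquad s\mapsto\iota_i\bigl((\partial^\alpha s)(f^ix,\cdot)\bigr).$$
Here $\partial^\alpha$ is taken in the first variable, in local coordinates at $f^ix$. Taking $q$-jets gives a map of vector bundles
$$\Phi\colon V\otimes\mathcal O\longrightarrow\mathcal E=\bigoplus_{i,\alpha}J^q(2mL).$$

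If $\Phi(s)$ vanishes at $y$, then $s$ has order greater than $q$ at all the points $(f^ix,f^iy)$. By Lemma 13 on $X\times X$, this forces $s=0$. So $w=\bigwedge^R\Phi$ is a non-zero section of $\bigwedge^R\mathcal E$.

**3) Its multiplicities.** Put $\Sigma=\{f^lx:|l|\le N\}$. For every $i$, the point $(f^ix,f^i(f^lx))$ lies on the graph of $f^l$. So for $s\in V_l$, the section $\Phi(s)$ has order at least $u-2q$ at $f^lx$. Computing $w$ in a basis of $V$ adapted to $V_l$, for each $l$ in turn, gives
$$\operatorname{ord}_\Sigma w\ge\tfrac R2(u-2q).$$

The bundle $\bigwedge^R\mathcal E$ has a filtration by subbundles whose quotients are direct summands of bundles $(\Omega^1)^{\otimes j}\otimes\mathcal O(2RmL)$ with $j\le Rq$. The leading term of $w$ is a non-zero section of one such quotient, and its order on $\Sigma$ is at least that of $w$. Lemma 10, and Lemma 13 on $X$, now give
$$\tfrac R2(u-2q)\le(Rq+2Rm)\,\eta\varepsilon+nRq .$$
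Divide by $R\varepsilon m$ and let $m\to\infty$. We obtain
$$c/2\le\eta(n+3+\eta\varepsilon)\le(3n+5)\eta,$$
contrary to the choice of $\eta$. ∎

## 5. Derived-length bounds by dynamical type

Let $G\subseteq\operatorname{Bir}(X)$ be finitely generated and solvable. It is defined over a finitely generated field. Over such a field, finite groups of birational transformations of a fixed variety have bounded order, by Prokhorov and Shramov [PS, Theorem 1.4] together with Birkar's theorem [B]. In particular, *every torsion subgroup of $G$ is finite*.

Let $E\subsetneq\mathbb C(X)$ be maximal among the proper $G$-invariant algebraically closed subfields containing $\mathbb C$. Let $N$ be the kernel of the action on $E$, and let $F$ be the geometric generic fibre. In this section, we assume that $r=\dim F\ge2$.

The variety $F$ is defined over $\overline E$, which is abstractly isomorphic to $\mathbb C$. We have $N\subseteq\operatorname{Bir}(F)$. Degrees and $\lambda_1$ are computed on $F$.

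Let $\widetilde G$ be the group of all extensions of elements of $G$ to $\overline E(F)=\mathbb C(X)\otimes_E\overline E$. Conjugation by $\widetilde G$ preserves $\lambda_1$. By Galois descent and the maximality of $E$:

**(M)** The only $\widetilde G$-invariant algebraically closed subfields of $\overline E(F)$ containing $\overline E$ are $\overline E$ and $\overline E(F)$.

### 5.1. Abelian normal subgroups

**Lemma 14.** *Let $A\subseteq N$ be abelian and normal in $G$. Then $A_0=\{a\in A:\lambda_1(a)=1\}$ is a normal subgroup of $G$, and $D^sG$ centralises $A/A_0$, where $s=\psi(\mathfrak S_r)$.*

*Proof.* Write $A$ additively and put $\tau=\log\lambda_1$. Degrees are submultiplicative up to a constant, so $\tau$ is subadditive and positively homogeneous.

First consider a finitely generated subgroup, whose torsion we may ignore, and identify it with $\mathbb Z^d$. Then $\tau$ extends to $\mathbb R^d$ as the support function of a compact convex set $\Pi\ni0$. By subadditivity, $\log\deg(a)=\tau(a)+o(|a|)$. We claim that $\Pi$ is a polytope with at most $r$ non-zero vertices.

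Let $H$ be ample on $F$. Among the lattice points in the Euclidean ball of radius $R$, choose $a_1,\dots,a_r$ maximising $(a_1^*H\cdots a_r^*H)$, and put $Q=\sum a_i^*H$. Every $a$ in this ball satisfies $(a^*H\cdot Q^{r-1})\le r^{r-1}(Q^r)$. By Siu's inequality, $r^rQ-a^*H$ is pseudo-effective. Intersecting with $(b^*H)^{r-1}$ gives
$$\deg(a-b)\le r^r\sum_i\deg(a_i-b)\qquad(b\in\mathbb Z^d).$$
Take logarithms, divide by $R$, and let $R\to\infty$ along a subsequence. We get points $x_1,\dots,x_r$ of the unit ball such that
$$\tau(x+y)\le\max_i\tau(x_i+y)\qquad(|x|\le1,\ y\in\mathbb R^d).$$
Let $y$ tend to infinity in a direction that exposes a point $\chi\neq0$ of $\Pi$. Then $\chi(x)\le\max_i\chi(x_i)$ on the unit ball, so $\chi$ is a positive multiple of some $x_i$. Each ray from $0$ contains at most one non-zero extreme point of $\Pi$. The claim follows from Straszewicz's theorem.

When the subgroup is enlarged, each vertex is the restriction of a vertex of the new polytope. So the number of non-zero vertices stabilises, and the vertices then extend uniquely. We obtain a canonical set of at most $r$ homomorphisms $\chi_i\colon A\to\mathbb R$ with $\tau=\max(0,\chi_1,\chi_2,\dots)$.

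Since $\lambda_1(a^{-1})\le\lambda_1(a)^{r-1}$, their common kernel is $A_0$. The group $G$ permutes them, so $D^sG$ fixes each of them. ∎

### 5.2. The case of dynamical degree one

**Proposition 15.** *Suppose that $N$ contains an infinite abelian normal subgroup $A$ of $G$ with $A=A_0$. If $r\ge3$, then $\ell(N)\le2r$. If $r=2$, then $\ell(N\cap D^3G)\le4$.*

*Proof.* For every finitely generated $B\subseteq A$, we have $\mathcal B(B)\ne\overline E$. To see this, add the generators one at a time, and apply Theorem 3 to the new generator on a model of the field already obtained. On the resulting subfield, the previous group and the new generator commute and both act with bounded degree. So the group they generate does too.

The fields $\mathcal B(B)$ are algebraically closed and decrease with $B$, so there is a smallest one. It is $\widetilde G$-invariant, and hence equals $\overline E(F)$ by (M). Thus each $B$ has bounded degree. By Weil's regularisation theorem, $B$ is Zariski dense in a commutative algebraic group acting on a model of $F$. Let $T_B$ be its identity component.

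The group $A$ has an element of infinite order, so $T_B\ne1$ for large $B$. The fields of $T_B$-invariants also decrease with $B$, and the smallest one is $\overline E$ by (M). For large $B$, the commutative group $T_B$ therefore has a dense orbit, on which it acts simply transitively. So $T=T_B$ has dimension $r$, is independent of $B$, and is normalised by $\widetilde G$.

The kernel of the action of $N$ on $\operatorname{Lie}T$ centralises $T$, so it equals $N\cap T$. Hence $\overline N=N/(N\cap T)$ embeds in $\mathrm{GL}_r(\overline E)$. For $r\ge3$, we get $\ell(N)\le1+\rho(r)\le2r$.

Let $r=2$. A solvable subgroup of $\mathrm{PGL}_2(\mathbb C)$ is either metabelian or isomorphic to $\mathfrak S_4$ (see [FH, §2.1]). If the projective image of $\overline N$ is metabelian, then $\ell(N)\le4$. Otherwise $\overline N/Z(\overline N)\simeq\mathfrak S_4$. This group is centreless and has only inner automorphisms, so $N\cap D^3G$ maps trivially to it. Then $\ell(N\cap D^3G)\le2$. ∎

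### 5.3. The remaining case

**Proposition 16.** *Suppose that $N$ contains no subgroup as in Proposition 15. Put $s=\psi(\mathfrak S_r)$ and $C=N\cap D^sG$. Then $C$ contains a finite normal subgroup $T$ of $G$ such that $C/T$ is central in $D^sG/T$.*

*Proof.* We may assume that $C$ is infinite. Let $S$ be the last infinite term of its derived series. As $S'$ is finite, the torsion elements of $S$ form a subgroup $T$, which is finite. The quotient $S/T$ is torsion-free abelian.

The group $C_S(T)$ has class at most $2$ and finite index in $S$. On it, raising to the power $2|T|$ is a homomorphism. Its image $A$ is torsion-free, abelian and normal in $G$, and it embeds in $S/T$ with torsion cokernel. By hypothesis, $A_0=1$. By Lemma 14, $D^sG$ centralises $A$, and hence also $S/T$.

It remains to show that $S=C$. Otherwise $S=S_1'$ for some $S_1\subseteq C$, and $S_1/T$ has class $2$. Choose $x,y\in S_1$ such that $z=[x,y]\notin T$. Then
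$$z^{j^2}\in[x^j,y^j]\,T ,$$
so $\deg(z^{j^2})$ grows at most exponentially in $j$. Thus $\lambda_1(z)=1$. But $A$ contains a non-trivial power of $z$, which contradicts $A_0=1$. ∎

## 6. Proof of the main theorem

We first construct the extremal groups, extending the example in [FH, §5.2].

**Lemma 17.** *Let $\Gamma\subseteq\operatorname{Bir}(Y)$ be solvable with $\ell(\Gamma)=d\ge1$. Then the subgroup $G=\mathrm{Aff}_1(\mathbb C(Y))\rtimes\Gamma$ of $\operatorname{Bir}(Y\times\mathbb P^1)$ has derived length $d+2$.*

*Proof.* Clearly $\ell(G)\le d+2$. Take $1\ne\gamma\in D^{d-1}\Gamma$. Repeated commutators with $\gamma$ show that $D^dG$ contains the image of $(\gamma-1)^d$ on the multiplications $\mathbb C(Y)^*$, and its image on the translations $\mathbb C(Y)$.

Choose a function $u$ with $\gamma u\ne u$. In the permutation module over $\mathbb Q$ spanned by its orbit, we have $(\gamma-1)^d[u]\neq0$, whether the orbit is finite or infinite. Considering zeros and poles in $t$, we see that for general $t\in\mathbb C$, the operator $(\gamma-1)^d$ kills neither $u+t\in\mathbb C(Y)^*$ nor $1/(u+t)\in\mathbb C(Y)$.

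So $D^dG$ contains a non-trivial multiplication and a non-trivial translation. They do not commute. ∎

*Proof of Theorem 1.* Starting from $\mathfrak S_4\subset\mathrm{PGL}_2(\mathbb C)$, Lemma 17 gives $\psi(\operatorname{Bir}(\mathbb P^n))\ge2n+1$.

We prove the upper bound by induction on $n$. For $n\le2$, the variety $X$ is rational, and the bound is $\psi(\mathrm{PGL}_2(\mathbb C))=3$ or the theorem of [FH]. Let $n\ge3$, and let $G\subseteq\operatorname{Bir}(X)$ be solvable. Derived length is attained on a finitely generated subgroup, so we may assume that $G$ is finitely generated. By Theorem 2, we may also assume that $G$ is infinite.

The functions with finite $G$-orbit then form a proper, invariant, algebraically closed subfield. Choose a maximal such subfield $E$ containing it, and define $N$, $F$ and $r$ as in Section 5. A model of $E$ is rationally connected of dimension $n-r$. By induction,
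$$D^aG\subseteq N,\qquad a=2(n-r)+1 .$$

**1) The fibres are curves.** Here $a=2n-1\ge3$. If $F$ had genus $g\ge2$, the map $X\dashrightarrow M_{g,1}$ sending a point to its pointed fibre would be $G$-invariant and non-constant on the fibres. It would give a $G$-invariant function outside $E$, which is impossible.

So $g\le1$, and $N$ is metabelian or isomorphic to $\mathfrak S_4$. In the latter case, $D^3G$ centralises $N$, so $D^aG=1$. In both cases, $\ell(G)\le a+2=2n+1$.

**2) We have $r\ge2$, and Proposition 15 applies.** If $r=2$, then $a\ge3$. So for every $r$ we get $\ell(D^aG)\le2r$, and $\ell(G)\le2n+1$.

**3) We have $r\geq2$, and Proposition 16 applies.** Then $D^{\max(a,s)+1}G$ is finite. We have $a\le2n-3$ and $s=\psi(\mathfrak S_r)\le r-1$. Hence $D^{2n-2}G$ is finite, and for $n\ge4$ we conclude by Theorem 2.

Let $n=3$. By Theorem 2, it suffices to show that $D^3G$ is finite.

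- If $r=3$, then $\max(a,s)=2$, and we are done.
- If $r=2$, then $s=1$ and $G/N\subseteq\mathrm{PGL}_2(\mathbb C)$. When $G/N$ is metabelian, $D^2G\subseteq C$, so $D^3G\subseteq T$. Otherwise $G/N\simeq\mathfrak S_4$. Then $C/T$ is a central subgroup of finite index in $G'/T$, and $D^2G$ is finite by Schur's theorem. ∎
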